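\documentclass{epl}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Prewetting transition on a random-field substrate:\\ proof of the creep law for the film edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\shorttitle{Proof of the creep law for a film edge}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We prove the creep law for the standard model of a prewetting film edge, an infinite elastic line in a two-dimensional random field with heat-bath dynamics. At any temperature $T>0$ and for all small spreading forces $f$, the mean velocity lies between $\exp(-C\sigma^2/Tf)$ and $\exp(-c\sigma^2/Tf)$. Here $\sigma$ is the disorder strength and $c$, $C$ are pure numbers. The creep exponent is therefore exactly $1$, with no logarithmic correction. No hypothesis is made on the energy barriers. It follows that the invasion threshold is a cross-over, and that the width of the hysteresis loop decreases as $\sigma^2/(T\ln t)$ with the observation time $t$.
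\end{abstract}

\section{Introduction}
Prewetting was predicted as a first order transition between a thin and a thick adsorbed film~\cite{ebner}. On solid substrates it is usually hysteretic, either because the new phase has to be nucleated or because the boundary between the phases is pinned. M\"uller and Dupont-Roc~\cite{muller} isolated the second mechanism by imaging a helium film on cesium, and saw its edge creep forward. They proposed to describe the velocity by the activated law
\begin{equation}\label{creep}
\ln v\sim-f^{-\mu}/T ,
\end{equation}
with the random-field exponent $\mu=1$, and suggested that the observed threshold is only a cross-over. Their velocities covered too narrow a range to test the exponent.

Law (\ref{creep}) comes from scaling arguments~\cite{villain,ioffe} which assume that barriers scale like equilibrium energy fluctuations and that typical barriers set the velocity. It is supported by the functional renormalization group near four dimensions~\cite{chauve} and by simulations of effective dynamics~\cite{ferrero}, recent versions of which take the barrier scaling as an input~\cite{russo}. There are also reasons for doubt. Simulations of the random-field Ising model gave exponents that depend on the disorder~\cite{dong}. For a related polymer model it has been argued that rare traps make the velocity vanish at small force~\cite{monthus}. Estimates of barriers leave room for logarithmic factors~\cite{drossel}, and the ground state energy of the random-field line does contain one~\cite{otto}.

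Rigorous results concern ground states~\cite{otto,dembin}, or pinning and propagation without thermal noise~\cite{dirr,dondl,bodineau,fischer}. The extension to positive temperature was raised as an open problem in~\cite{bodineau}, and we know of no proof of either the upper or the lower bound contained in (\ref{creep}). In this paper we prove both for the random-field line. The work is entirely analytical.

\section{Model and procedure}
The thick film occupies the region below the heights $h_x\in\mathbb R$, $x\in\ZZ$. Its energy is
\begin{equation}\label{energy}
\HH(h)=\sum_x\Big[\frac\gamma2(h_{x+1}-h_x)^2+\sigma W_x(h_x)-fh_x\Big],
\end{equation}
where $\gamma$ is the line tension and $f$ the spreading force. The \emph{substrate} $(W_x)$ consists of independent two-sided standard Brownian motions. They represent a white-noise binding energy integrated over the covered area. We set $k_B=1$ and measure heights in units of $(\sigma/\gamma)^{2/3}$ and energies in units of $\sigma^{4/3}\gamma^{-1/3}$. Then $\gamma=\sigma=1$, and the reduced product $Tf$ stands for $Tf/\sigma^2$.

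Initially the $h_x$ are independent and uniform on $[-1,0]$. At step $t=1,2,\dots$ each site with the parity of $t$ is independently resampled from its conditional Boltzmann law,
\begin{equation}
K_x(dy)\propto e^{-[(y-m_x)^2+W_x(y)]/T}dy,\qquad m_x=(h_{x-1}+h_{x+1}+f)/2 .
\end{equation}
We write $\E$ for the average over all randomness. An overbar denotes $\E$ followed by the average over even and odd indices. The newly wetted area per unit length is $A(t)=\overline{h_x(t)^+}$, where $y^+=\max(y,0)$.

The letters $c,C$ denote positive numerical constants that may change from line to line, while $C_T$ may depend on $T$. A length is \emph{large} if it exceeds a bound depending only on $T$. We write $\Delta$ for the second difference and $\KL$ for relative entropy. The energy of a \emph{segment} includes its bonds and its interior sites. For end heights $a,b$, its free energy is $S(a,b)$ and its \emph{chord} is the straight line joining the ends. We often use the Brownian bound
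\begin{equation}\label{bm}
\PP\Big(\sup_y\big(|W_x(y)|-\epsilon|y|\big)>s\Big)\le4e^{-2\epsilon s},
\end{equation}
together with three elementary properties.

\emph{Order.} The bond weight is totally positive of order two~\cite{karlin}. Hence $S(a,b')-S(a,b)$ is non-increasing in $a$ when $b'>b$. The Gibbs measure of a segment, possibly confined by a floor and a ceiling, increases stochastically with the end heights, the floor, the ceiling and $f$. Sampling the heights in turn by quantile functions realizes this order for all parameters at once. In particular, the dynamics preserves order when each update is the quantile of an independent uniform variable $U_{x,t}$.

\emph{Shifts}~\cite{schulz}. For a non-random profile $g$, the potentials $W_x(g_x+\cdot)-W_x(g_x)$ have the same law as the $W_x$. If $\Delta g=-f$, the energy of a segment in terms of $h-g$ is that of the model with these potentials and zero force, plus an affine function of the end heights. For $f=0$ and length $n$ this gives $\E S(a,b)=\E S(0,0)+(a-b)^2/2n$. Also, moving the ends from $(0,0)$ to $(a,b)$ adds the chord to the mean profile.

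\emph{Single updates.} Consider the law proportional to $e^{-[(y-m)^2+V(y)]/T}$ on $\mathbb R$, or on a half-line $[a,\infty)$ containing $m$. Suppose that $|V(y)-V_0|\le G+2|y-m|$ there, for some constant $V_0$. Bounding the normalization by the integral over $[m,m+1]$ shows that the density is at most
\begin{equation}\label{single}
\exp\big\{[2G+7-\tfrac34(y-m)^2]/T\big\}.
\end{equation}
By (\ref{bm}), (\ref{single}) and induction on $t$, all moments of $h_x(t)$ are finite.

We also need an equilibrium estimate. Its proof adapts to $T>0$ the shift and concentration method used for ground states in~\cite{otto,dembin}. Let $\chi_J$ be the symmetric tent of height one on an interval $J$.

\begin{lemma}\label{static}
Let $f=0$, let $n\ge2$ be a power of two, and let $\pi$ be the Gibbs measure on $[0,n]$ with zero ends. There is a numerical $C_0$ such that, if $r\ge C_0$ and $r^2n\ge C_0T$, the following hold outside a set of substrates of probability $e^{-cr^3}$:
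\begin{align}
&\pi\big(|h_x|\le rn^{3/4}x^{1/4}\text{ for all }x\big)\ge1-e^{-cr^2n/T}\ge0.99,\label{tube}\\
&\pi\big(\max|h-jrn\chi_{[0,n]}|\le rn\big)\ge e^{-Cr^2n/T}\quad\text{for all integers }|j|\le20.\label{bent}
\end{align}
\end{lemma}

\pf Write $h=\sum_Ju_J\chi_J$ over the dyadic intervals of length $|J|\ge2$. The elastic energy is $\sum_J2u_J^2/|J|$. Put $\|h\|=\max_J|u_J|/(n^{3/4}|J|^{1/4})$. Since $\chi_J(x)\le\min(1,2x/|J|)$, we have $|h_x|\le C\|h\|n^{3/4}x^{1/4}$.

For a bounded set $\Omega$ let $F(\Omega)=-T\ln\int_\Omega e^{-\HH/T}$. As a function of the white noise, $F(\Omega)$ is Lipschitz with squared constant $\sup_\Omega\sum_x|h_x|$. It therefore has Gaussian tails about its mean with that variance~\cite{bogachev}.

Take $\Omega=\{\|h\|\le2s\}$, for which this variance is at most $Csn^2$. Put $k=n/|J|$, $d=sn^{3/4}|J|^{1/4}$ and $\Omega_J^\pm=\Omega\cap\{\pm u_J>d\}$. Translation by $\mp d\chi_J$ maps $\Omega_J^\pm$ into $\Omega$ and lowers the elastic energy by at least $2s^2n\sqrt k$. The shift property gives $\E F(\Omega_J^\pm)\ge\E F(\Omega)+2s^2n\sqrt k$. Hence $\pi(\Omega_J^\pm)\le e^{-s^2n\sqrt k/T}$, except with probability $2e^{-cs^3k}$.

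Sum over the signs, the $k$ intervals of each length, the lengths, and the values $s,2s,4s,\dots$. For $s$ and $s^2n/T$ above a numerical constant, this gives $\pi(\|h\|>s)\le e^{-cs^2n/T}$ except with probability $e^{-cs^3}$. Taking $s$ to be a small fixed multiple of $r$, so that $\Omega$ lies in the event in (\ref{tube}), proves (\ref{tube}).

Translation of this $\Omega$ by $jrn\chi_{[0,n]}$ raises the elastic energy, and hence $\E F$, by at most $Cr^2n$. By concentration the same holds for $F$, except with probability $Ce^{-cr^3}$. As $\pi(\Omega)\ge1/2$, (\ref{bent}) follows. \eop

\section{Prewetting transition through edge creep}

\begin{theorem}\label{main}
There are numerical constants $0<c<C$ with the following property. For every $T>0$ there is $f_0(T)>0$ such that, for $0<f<f_0(T)$ and all $t\ge0$,
\begin{equation}\label{area}
t\,e^{-C/Tf}-f^{-3}\le A(t)\le t\,e^{-c/Tf}+f^{-14}.
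\end{equation}
Every limit point $v$ of $\overline{h_x(t)}/t$ as $t\to\infty$ satisfies $e^{-C/Tf}\le v\le e^{-c/Tf}$.
\end{theorem}

The last sentence follows from (\ref{area}). Indeed, $-1-h$ has the law of the line driven by $-f$, which lies below the line driven by any $f'>0$. Letting $f'\to0$ in the upper bound shows that the negative part of $h_x(t)$ has mean $o(t)$.

Both bounds in (\ref{area}) are decided on a length of order $1/f$. For the lower bound we show that the line cannot be in equilibrium on that length, so that it must dissipate. For the upper bound we construct a metastable state.

\subsection{Relaxation of a segment}
We first bound relaxation times by a block recursion~\cite{martinelli}, using the splitting argument of~\cite{dubins} at each scale. Moving a line through successively shorter pieces is also the idea of~\cite{drossel}. The \emph{deviation} of a segment is its largest vertical distance from its chord, and $\Var_x$ is the variance in $h_x$ given the other heights.

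\begin{lemma}\label{relax}
Let $f=0$. Let $L$ and $R$ be powers of two, with $L$ large and $R$ at least a numerical constant $C_1\ge64$. Put $\ell=\max(2,L/R^2)$ and $D=R^4L$. Outside a set of substrates of probability $e^{-cR^3}$, the following holds for every segment of length $\ell$ in $[0,L]$ with ends in $(\ell/2)\ZZ$, and all end heights in $[-D,D]$. Its Gibbs measure $\pi$, confined to the strip $[-D,D]$, satisfies
\[
\pi(\text{deviation}>3R\ell)\le2e^{-cL/T},\qquad
\Var_\pi\phi\le e^{CL/T}\sum_x\pi(\Var_x\phi)\quad\text{for all }\phi\in L^2(\pi).
\]
\end{lemma}

\pf For $n=2,4,\dots,\ell$ put $r_n=R(\ell/n)^{1/4}$ and $w=r_nn$. Then $r_n^2n\ge\sqrt L\ge C_0T$. Apply Lemma~\ref{static}, after a shift, to every segment of length $n$ with ends in $(n/2)\ZZ$ and end heights on the grid $w\ZZ\cap[-2D,2D]$. There are at most $C(L/n)(D/n)^2\le Cr_n^{14}$ cases. The total failure probability is at most $\sum_nCr_n^{14}e^{-cr_n^3}\le e^{-c'R^3}$. Assume that no failure occurs.

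Take a confined segment of length $n$ with arbitrary ends in the strip. Remove the ceiling and raise each end to a grid point, by an amount between $w$ and $2w$. The tube of radius $w$ about the new chord lies above the floor, so conditioning on the floor only increases its probability. By order, (\ref{tube}) and the symmetric argument,
\begin{equation}\label{dev}
\pi(\text{deviation}>3w)\le2e^{-cr_n^2n/T}\le0.02 .
\end{equation}
For $n=\ell$ this is the first claim.

Now take a confined segment of length $2n\le\ell$. Let $y$ be its middle height and $\bar y$ the mean of its ends. Define a Markov chain $Q$ on $y$ by resampling the two halves given $y$, and then the central segment of length $n$. This chain is monotone and reversible. By (\ref{dev}), one step gives $|y_{\rm new}-\bar y|\le|y-\bar y|/2+6w$ with probability at least $1/2$. After $k=\lceil\log_2(2D/w)\rceil$ steps from any start, $|y-\bar y|\le13w$ with probability at least $2^{-k}$. In the next step, with probability at least $1/2$, the mean of the ends of the central segment is within $10w$ of $\bar y$.

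Fix $y_*$ within $3w$ of $\bar y$ and at least $3w$ from both walls. Remove the floor and lower each end of the central segment to a grid point, by an amount between $w$ and $2w$. Some tube in (\ref{bent}) then has the middle of its axis in $(y_*+w,y_*+2w]$, and this tube lies below the ceiling. By order, $Q^{k+1}$ takes any start above $y_*$ with probability at least
\[
\delta=2^{-k-1}e^{-Cr_n^2n/T}.
\]
Likewise it takes any start below $y_*$ with probability at least $\delta$. So $Q^{k+1}$ contracts the oscillation of bounded increasing functions by the factor $1-\delta$. These functions span a dense subspace of $L^2$. By the spectral theorem, the norm of $Q$ on centred functions obeys $\|Q\|\le1-\delta/(k+1)$.

Let $\Pi_1,\Pi_2$ be the orthogonal projections corresponding to the two resamplings, so that $Q=\Pi_1\Pi_2\Pi_1$. On centred functions $\|\Pi_1+\Pi_2\|\le1+\|\Pi_2\Pi_1\|=1+\|Q\|^{1/2}$. Therefore
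\[
\Var_\pi\phi\le2(k+1)\delta^{-1}\,\pi\big(\phi\,(2-\Pi_1-\Pi_2)\phi\big).
\]
Let $\Gamma_n$ be the best constant in the variance inequality valid for all our segments of length $n$ and all ends in the strip. The two halves are independent given $y$, so the last display gives $\Gamma_{2n}\le4(k+1)\delta^{-1}\Gamma_n$. Also $\Gamma_2=1$. If $\ell>2$, then $k\le C\ln L$ and $\sum_nr_n^2n\le CR^2\ell=CL$. Thus $\ln\Gamma_\ell\le CL/T+C\ln^2L$, which proves the second claim. \eop

The next lemma says that a segment can be held far from its chord only by a law that is out of equilibrium. Atypical substrates are accounted for by the tail of $\Xi$.

\begin{lemma}\label{hardy}
Let $f=0$ and let $L$ be a large power of two. There is a function $\Xi\ge0$ of $W_1,\dots,W_{L-1}$, with $\E e^{c\Xi}\le2$, such that every law $\nu$ on lines with fixed ends $h_0,h_L\in[0,L]$ satisfies
\[
\nu\big(\Xi L<\max|h_x|\le L^4\big)\le e^{CL/T}\sum_{0<x<L}\KL(\nu\|\nu K_x)+e^{-cL/T}.
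\]
\end{lemma}

\pf Let $R_0\ge C_1$ be the least power of two such that the conclusion of Lemma~\ref{relax} holds for all $R\ge R_0$. Then $\Xi=7R_0^3$ has an exponential tail.

Suppose that all the segments of length $\ell$ in Lemma~\ref{relax} have deviation at most $3R\ell$. The second differences on $(\ell/2)\ZZ$ are then at most $6R\ell$, and summing them gives
\[
\max|h_x|\le L+6R\ell(2L/\ell)^2/8+3R\ell\le7R^3L .
\]
On the event to be estimated, choose $R\in[R_0,L]$ with $7R^3L<\max|h_x|\le56R^3L$. The line lies in $[-D,D]$, and some segment $B$ of length $\ell$ has deviation above $3R\ell$. There are at most $L^2$ pairs $(R,B)$.

Fix a pair and condition on the heights outside the interior of $B$, its ends being in the strip. We may assume that the entropies are finite. Let $\phi^2$, with $\phi\ge0$, be the conditional density of $\nu$ with respect to the unconfined Gibbs measure $\pi$ of $B$. Let $\Sigma$ be the event that $B$ lies in the strip, $E\subset\Sigma$ the event that its deviation also exceeds $3R\ell$, and $\phi_0=\pi(\phi|\Sigma)$. Then
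\[
\pi(\phi^21_E)\le2\pi\big((\phi-\phi_0)^21_\Sigma\big)+2\phi_0^2\,\pi(E)
\le2e^{CL/T}\sum_x\pi(\Var_x\phi)+2\pi(E|\Sigma).
\]
Here we used Lemma~\ref{relax}, the bound $\phi_0^2\le1/\pi(\Sigma)$, and the inequality $K_x(I)\Var_{K_x(\cdot|I)}\phi\le\Var_{K_x}\phi$ for an interval $I$. The variance of $\phi$ is at most the entropy of $\phi^2$. So $\pi(\Var_x\phi)$, averaged over the conditioning, is at most $\KL(\nu\|\nu K_x)$. Finally $\pi(E|\Sigma)\le2e^{-cL/T}$, and we sum over the pairs. \eop

\subsection{Lower bound on the invaded area}
A moving line spends most of its time in the worst traps, so the substrate that it sees is not typical. We control this selection by the path counting of Coville, Dirr and Luckhaus and of Dondl and Scheutzow~\cite{dondl}, in the following form.

\begin{lemma}\label{count}
Let $\xi_k(i,j)\ge0$, for $k,i,j\in\ZZ$, satisfy $\E e^{c\xi_k(i,j)}\le2$. Assume that the families $\xi_k$ with even $k$ are independent, and likewise those with odd $k$. Let $Y_k$ be integrable integer variables, depending on $\xi$ in any way, such that the laws of $\Delta Y_k$ and $\xi_k(Y_{k-1},Y_{k+1})$ depend only on the parity of $k$. Then
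\[
\overline{\xi_k(Y_{k-1},Y_{k+1})}\le C+C\ln\big(1+\overline{|\Delta Y_k|}\big).
\]
\end{lemma}

\pf Let $\omega(j)\propto(1+|j|)^{-2}$ be a probability on $\ZZ$, and put
\[
Z=\sum_{y_0,\dots,y_{n+1}}\omega(y_0)\omega(y_1)\prod_{k=1}^n\omega(\Delta y_k)\,e^{c\xi_k(y_{k-1},y_{k+1})/2}.
\]
The Cauchy--Schwarz inequality between the two parities gives $\E Z\le2^{n/2}$, so $\E\ln Z\le n$. Bound $Z$ below by the term $y=Y$, divide by $n\to\infty$, and use the concavity of the logarithm. \eop

Let $L$ be the least power of two with $fL\ge C_2$, where the numerical constant $C_2$ is fixed below. It is large when $f$ is small. Consider the law of $h_x(s)$ given the substrate and the other heights within distance $L$ at time $s$. Let $\kappa_x(s)$ be its mean relative entropy with respect to $K_x$, and put $\kappa(s)=\max_x\kappa_x(s)$. By convexity, conditioning on fewer heights can only lower this mean, as long as both neighbours are kept. We claim that
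\begin{equation}\label{diss}
\kappa(s)\ge e^{-C_3L/T}\qquad\text{for all }s,
\end{equation}
where $C_3$ exceeds by one the constant $C$ of Lemma~\ref{hardy}. Suppose that (\ref{diss}) fails at some time $s$.

We first bound $u_x=h_x-m_x=-(\Delta h_x+f)/2$. Put $Y_x=\lfloor h_x\rfloor$ and
\[
\xi_x(i,j)=\sup_y\Big(\big|W_x(y)-W_x(\tfrac{i+j}2)\big|-\big|y-\tfrac{i+j}2\big|\Big).
\]
Then (\ref{single}) applies to $K_x$ with $G=\xi_x(Y_{x-1},Y_{x+1})+2$. The entropy inequality $\nu(\psi)\le\KL(\nu\|\pi)+\ln\pi(e^\psi)$, with $\psi=u_x^2/2T$, gives $\overline{u_x^2}\le2T\kappa(s)+4\overline G+C_T$. By (\ref{bm}) and Lemma~\ref{count}, $\overline G\le C+C\ln(4+2\overline{|u_x|})$. Hence $\overline{u_x^2}\le C_T$.

Next put $y_k=h_{kL/2}/L$ and redefine $Y_k=\lfloor y_k\rfloor$. On the segment of length $L$ centred at $kL/2$, let $g$ be the parabola with $\Delta g=-f$ and ends $iL,jL$. Let $\Xi_k(i,j)$ be the variable of Lemma~\ref{hardy} for $h-g$. Now take $(i,j)=(Y_{k-1},Y_{k+1})$, and put $M_k=\max|h-g|/L$ on that segment.

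Since $\Delta(h-g)=-2u$, we have $M_k\le1+\sum_x|u_x|$ with $x$ running over the segment. So $\overline{M_k^2}\le C_TL^2$. Apply Lemma~\ref{hardy} conditionally on the substrate and the two ends. Separating the cases $M_k\le\Xi_k$, $\Xi_k<M_k\le L^3$ and $M_k>L^3$, we find for large $L$
\[
\overline{M_k}\le\overline{\Xi_k}+L^3\big(Le^{-L/T}+e^{-cL/T}\big)+C_T/L\le\overline{\Xi_k}+1 .
\]
By the definition of $g$, $|\Delta y_k+fL/4|\le4M_k$. Translation invariance gives $\overline{\Delta y_k}=0$. Hence
\[
fL\le16\,\overline{M_k},\qquad\overline{|\Delta Y_k|}\le8\,\overline{M_k}+2 .
\]
Lemma~\ref{count} now yields $\overline{M_k}\le C+C\ln(3+8\overline{M_k})$. So $\overline{M_k}$, and with it $fL$, is below a numerical constant that does not depend on $C_2$. Choosing $C_2$ larger gives a contradiction and proves (\ref{diss}).

It remains to pay for this lack of equilibrium with the work of the force, using the free energy as in Holley's method~\cite{holley}. Fix $t$ and close the line into a ring of $N>4(L+t)$ sites, with $N$ a multiple of $2L$. Information travels one site per step, so $A(s)$ and $\kappa(s)$ are unchanged for $s\le t$. Let $\nu_s$ be the density of the ring at time $s$ given the substrate, and put $\mathcal F_s=\int(\HH+T\ln\nu_s)\,\nu_s$. The chain rule for entropy gives $\mathcal F_s-\mathcal F_{s+1}=T\,\KL(\nu_s\|\nu_{s+1})$.

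For $s\ge1$, $\kappa_x(s)$ vanishes on the sublattice just updated. So $\kappa(s)$ is attained at a site $x$ of the other one. Expand $\KL(\nu_s\|\nu_{s+1})$ by the chain rule, revealing the sites $x+2L\ZZ$ last. Each of them contributes at least $\kappa(s)$ on average, whence
\begin{equation}\label{drop}
\E(\mathcal F_s-\mathcal F_{s+1})\ge NT\kappa(s)/2L .
\end{equation}

Initially $\E\mathcal F_0\le2N$. By (\ref{bm}), $W_x(y)\ge-G_x-f|y|/2$ with $\E G_x\le C/f$. Therefore $W_x(y)-fy\ge-G_x+f|y|/2-2fy^+$. The Gibbs variational principle for the potential $f|y|/2$ then gives
\[
\E\mathcal F_t/N\ge-C/f-T\ln(4T/f)-2fA(t).
\]
Summing (\ref{drop}) and using (\ref{diss}), we obtain
\[
2fA(t)+C_T/f\ge(t-1)\,\frac T{2L}\,e^{-C_3L/T}.
\]
Since $L<2C_2/f$, this proves the lower bound in (\ref{area}).

\subsection{Construction of a metastable state}
We now find points of the plane that the line avoids. A potential step placed at such a point is almost invisible to the dynamics, yet enough steps can cancel the force. From here on, $\ell$ is a large power of two.

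\begin{lemma}\label{fluct}
For $f=0$ and a segment of length $\ell$, put $\rho(a,b)=S(a,b)-S(0,0)-(a-b)^2/2\ell$. There is a numerical $C_4$ such that, with probability at least $0.9$,
\[
|\rho(a,b)|\le C_4\ell+|a|\qquad\text{for all }a\in\mathbb R,\ |b|\le8\ell .
\]
\end{lemma}

\pf We first show that, for fixed $a$ and $M$,
\begin{equation}\label{doob}
\E\sup_{|b|\le M}|\rho(a,b)-\rho(a,0)|^2\le CM\ell .
\end{equation}
The difference is centred by the shift property. We use the Maurey--Pisier rotation~\cite{pisier}. With an independent copy $W'$, put $W^\theta=W\cos\theta+W'\sin\theta$. Its derivative $\dot W$ in $\theta$ is independent of $W^\theta$ and has the same law. By Jensen's inequality and integration over a quarter turn, it is enough to prove (\ref{doob}) for the $\theta$-derivative of $S(a,b)-S(a,0)$.

This derivative is the thermal average of $\sum_x[\dot W_x(h_x^b)-\dot W_x(h_x^0)]$, where $h^b$ is an ordered family of Gibbs samples with ends $a,b$. Given this family, the sum is a martingale in $b\ge0$. Its variance $\sum_x(h_x^b-h_x^0)$ has mean at most $b\ell/2$ by the shift property. The case $b\le0$ is the same. Doob's and Jensen's inequalities give (\ref{doob}), which also holds with the two ends exchanged.

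For $a\in[j\ell,(j+1)\ell]$, order places $S(a,b)-S(a,0)$ between its values at the two endpoints. Thus, for $|b|\le8\ell$,
\[
|\rho(a,b)|\le|\rho(a,0)|+\max_{i=j,j+1}|\rho(i\ell,b)-\rho(i\ell,0)|+8\ell .
\]
By (\ref{doob}), the supremum of $|\rho(a,0)|$ over $|a|\le2^k\ell$ exceeds $(s+2^k)\ell/4$ with probability at most $C2^k/(s+2^k)^2$. The supremum over $b$ of $|\rho(i\ell,b)-\rho(i\ell,0)|$ exceeds $(s+|i|)\ell/4$ with probability at most $C/(s+|i|)^2$. The sums over $k\ge0$ and $i\in\ZZ$ are at most $C/s$, and a large numerical $s$ gives the result. \eop

Consider the columns $-\ell,\dots,\ell$. Weight $h_{-\ell}$ by a finite non-zero measure $\alpha$, fix $h_\ell=z$, and let $\pi_z$ be the resulting Gibbs law of $h_0$. A height $y_0$ has a \emph{core} $y_0+[-\ell,\ell]$ and a \emph{cell} $y_0+[-8\ell,8\ell]$. We call $y_0$ a \emph{gap} if
\begin{equation}\label{gap}
\pi_z(\text{core})\le e^{-\ell/T}\pi_z(\text{cell})\qquad\text{for every }z\in\mathbb R .
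\end{equation}

\begin{lemma}\label{gaps}
There is a numerical $p>0$ such that, for any non-random $\alpha$, $f$ and $y_0$, the height $y_0$ is a gap with probability at least $p$.
\end{lemma}

\pf Subtracting a parabola reduces the problem to $f=0$ and $y_0=0$. This translates $\alpha$ and multiplies it by an exponential. For the new $\alpha$, define the probability $\alpha'(da)\propto e^{-a^2/2\ell T}\alpha(da)$. Changing the slope of the parabola translates $\alpha'$, so we may assume that $0$ is a median of $\alpha'$.

Put $I_0=[-\ell,\ell]$ and $I_\pm=\pm[7\ell,8\ell]$. It suffices to obtain, for a single $z$,
\begin{equation}\label{onez}
\pi_z(I_0)\le e^{-\ell/T}\min\{\pi_z(I_+),\pi_z(I_-)\}.
\end{equation}
Indeed, by order, increasing $z$ lowers $\pi_z(I_0)/\pi_z(I_+)$, and decreasing $z$ lowers $\pi_z(I_0)/\pi_z(I_-)$.

Define $q\ge0$ by $e^{q/T}=\int e^{2|a|/T}d\alpha'$. By symmetry assume that $a\le0$ carries at least half of this integral. Jensen's inequality gives $\int_{a\le0}e^{6|a|/T}d\alpha'\ge e^{3q/T}/8$. Choose the non-random value $z=q/5$, and shift the right half by a straight line so that its right end becomes $0$.

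With probability at least $0.7$, Lemma~\ref{fluct} holds on both halves and $|W_0|\le\ell$ on the cell. Up to normalization and factors between $e^{-C\ell/T}$ and $e^{C\ell/T}$, the density of $\pi_z$ on the cell is then
\[
e^{zy/\ell T}\int e^{[ay/\ell-\rho(a,y)]/T}\alpha'(da),
\]
where $\rho$ refers to the left half. Up to such factors again, this is at most $e^{(q+z)/T}$ on $I_0$, at least $e^{7z/T}$ on $I_+$, and at least $e^{(3q-8z)/T}$ on $I_-$. Since $q+z=6q/5$ and $7z=3q-8z=7q/5$, there is a numerical $C_5$ with
\begin{equation}\label{before}
\pi_z(I_0)\le e^{C_5\ell/T}\min\{\pi_z(I_+),\pi_z(I_-)\}.
\end{equation}

Put $C_6=C_5+3$. Apply (\ref{tube}) to the right half, for the four starting heights $\pm\ell,\pm7\ell$. Take $r$ to be a numerical power of two with $r\ge C_0$ and $cr^2\ge C_6$, so large that the total failure probability is below $0.2$. Put $\ell'=\ell/r^4$. By order, on the columns $1,\dots,\ell'$ a line started in $I_0$ stays in $[-2\ell,2\ell]$, except with Gibbs probability $2e^{-C_6\ell/T}$. A line started in $I_\pm$ avoids $(-3\ell,3\ell)$ on these columns with Gibbs probability at least $1/2$.

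Add to the potential of each of these columns a bump $\psi$, equal to $C_6\ell/\ell'$ on $[-2\ell,2\ell]$, zero outside $[-3\ell,3\ell]$, and linear in between. The weight of $I_0$ is multiplied by at most $3e^{-C_6\ell/T}$, and those of $I_\pm$ by at least $1/2$. For $\ell\ge T$, (\ref{before}) becomes (\ref{onez}).

Thus $W+\psi$ satisfies (\ref{onez}) with probability at least $1/2$. Additive constants in the potentials play no role, and the added force has squared $L^2$ norm $2C_6^2r^4$, independent of $\ell$. By the Cameron--Martin formula~\cite{bogachev} and the Cauchy--Schwarz inequality, $W$ itself satisfies (\ref{onez}) with probability at least $p=\frac14\exp(-2C_6^2r^4)$. \eop

Because $\alpha$ and $z$ are arbitrary, steps can be inserted from left to right without destroying the gaps already used. The resulting state plays the part of the stationary supersolutions constructed at zero temperature in~\cite{dirr}. Put
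\[
\lambda=p/(512\,\ell),\qquad H=\ell^{14}.
\]

\begin{lemma}\label{meta}
Let $|f|\le\lambda$ and let $N\le e^{\ell/T}$ be a multiple of $2\ell$. Outside a set of substrates of probability $e^{-\ell/T}$, there is a law $\tilde\pi$ on lines with $h_0=h_N=0$ such that
\[
\tilde\pi(\max|h_x|>H)\le e^{-\ell/T},\qquad
\|\tilde\pi K_x-\tilde\pi\|_{\rm TV}\le3e^{-\ell/2T}\quad(0<x<N).
\]
\end{lemma}

\pf \emph{Definition of $\tilde\pi$.} We add potentials $\Phi_k$ on the columns $x_k=(2k+1)\ell$, for $k=0,1,\dots$ in turn. Let $\alpha_k$ be the weight of $h_{2k\ell}$ obtained by integrating over the columns to its left, with the earlier $\Phi$'s and its own site potential included. Thus $\alpha_0=\delta_0$. Mark the height $16j\ell$, $j\ne0$, if it is a gap of column $x_k$ for $\alpha_k$, or if its modulus exceeds $2H$. Let $\Phi_k(y)$ be $\ell/2$ times the number of marks between $0$ and $y$. Let $\tilde\pi$ be the Gibbs measure of $\tilde\HH=\HH+\sum_k\Phi_k(h_{x_k})$.

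Given $h_{x_k+\ell}=z$, the law of $h_{x_k}$ under $\tilde\pi$ is proportional to $e^{-\Phi_k/T}\pi_z$. The cells do not overlap, and $\Phi_k$ varies by at most $\ell/2$ on each. So (\ref{gap}) gives
\begin{equation}\label{avoid}
\tilde\pi(h_{x_k}\text{ is in the core of a marked gap})\le e^{-\ell/2T}.
\end{equation}

We require three properties of the substrate, for $0<x<N$ and all real $y$:
\begin{itemize}
\item[(i)] every height $16j\ell$, $j\ne0$, is marked for at least $p\ell^2/2$ out of any $\ell^2$ consecutive values of $k$;
\item[(ii)] $|W_x(y)|\le\ell^3+\lambda|y|$;
\item[(iii)] $|W_x(y)-W_x(m)|\le\ell^{3/2}+|y-m|$ for all integers $|m|\le H+2$.
\end{itemize}
Given the columns up to $2k\ell$, each mark on $x_k$ has probability at least $p$ by Lemma~\ref{gaps}. Comparison with a binomial variable shows that (i) fails with probability at most $CNHe^{-p\ell^2/8}$. By (\ref{bm}), (ii) or (iii) fails with probability at most $CNHe^{-c\ell^{3/2}}$. The sum is below $e^{-\ell/T}$ for large $\ell$.

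\emph{Confinement.} Take a window of $M=2\ell^3$ consecutive sites. By (i), the $\Phi_k$ in this window satisfy $\sum_k\Phi_k(y)\ge M(4\lambda|y|-1)$. Let $\omega$ be the oscillation of $h$ on the window, and $y$ the point of $[\min h,\max h]$ nearest to $0$. Then $\Phi_k(h_{x_k})\ge\Phi_k(y)$ and $|h_x|\le|y|+\omega$. The elastic energy is at least $\omega^2/2M$, and $\omega^2/2M-4\lambda M\omega\ge-8\lambda^2M^3$. The elastic energy and the steps of the window therefore add up to at least
\[
4\lambda\sum_x|h_x|-8\lambda^2M^3-M\ge\sum_x\big(4\lambda|h_x|-\ell^4/2\big).
\]

If $\max|h_x|>H$, the maximum lies in a stretch of $n$ consecutive sites with $|h_x|>\ell^6$, whose two adjacent heights have modulus at most $\ell^6$. Fix the position of the stretch and condition on these two heights. Cut the stretch into windows, leaving an incomplete one next to an end. There $|h_x|\le\ell^6+\omega$, with the end included in $\omega$, so the same computation bounds its elastic energy below by $4\lambda\sum|h_x|-\ell^8$. With (ii) and $|f|\le\lambda$, the energy of the stretch is at least
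\[
\sum_x\big(2\lambda|h_x|-\ell^4\big)-\ell^8\ge\lambda H/2+\lambda\sum_x|h_x|-\ell^8 .
\]
Configurations with the $n$ heights in $[0,1]$ have energy at most $2\ell^{12}+2n\ell^3$. The conditional probability of the stretch is thus at most
\[
e^{(3\ell^{12}-\lambda H/2)/T}\Big(\frac{2T}\lambda\,e^{(2\ell^3-\lambda\ell^6)/T}\Big)^n\le e^{-\ell^{12}/T}.
\]
There are at most $N^2$ positions, which proves the first claim.

\emph{Near invariance.} The heat-bath update $\tilde K_x$ of $\tilde\HH$ preserves $\tilde\pi$. It differs from $K_x$ only for $x=x_k$. Suppose that both neighbours of $x$ lie in $[-H,H]$. By (iii) and (\ref{single}) with $G=2\ell^{3/2}$, both updates land within $\ell/2$ of $m_x$, except with probability $e^{-c\ell^2/T}$.

If this interval contains no mark, $\Phi_k$ is constant on it, and the two updates differ by at most $2e^{-c\ell^2/T}$ in total variation. If it contains a mark, that mark is a gap, and $\tilde K_x$ lands in its core with probability at least $1/2$. By (\ref{avoid}) this case has $\tilde\pi$-probability at most $2e^{-\ell/2T}$. Adding these errors to the first claim gives the second. \eop

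\subsection{Upper bound on the invaded area}
Let $\ell$ be the largest power of two with $f\le\lambda$, and let $\tau$ be the largest even integer not exceeding $e^{\ell/40T}$. Take $N\le4\tau$ and run the true dynamics from $\tilde\pi$ with frozen ends. After $s$ steps its law is within $3sNe^{-\ell/2T}$ of $\tilde\pi$. Hence, including the average over substrates,
\begin{equation}\label{stay}
\PP(\text{this line leaves }[-H,H]\text{ within }\tau\text{ steps})\le C\tau^{-17}\le\tau^{-16}.
\end{equation}
To reach arbitrary times we must show that the rare failures of (\ref{stay}) cannot combine into a fast front.

Box $(i,j)$ consists of the columns $[(i-1)\tau,(i+2)\tau)$ and the times $(j\tau,(j+1)\tau]$. For a level $a$, let $h^a$ be the line that starts flat at $a$ at time $j\tau$, is frozen outside the box, and has a floor at $a$. It is driven by the same variables $U_{x,t}$ as $h$. If $h(j\tau)\le a$ on the columns of the box, then $h\le h^a$ on $[i\tau,(i+1)\tau)$ throughout its duration.

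Put $n_0=\tau^3$. For an integer $n>n_0$, let $E_n$ be the event that some $U_{x,t}$ of the box exceeds $1-e^{-n}$, or that $\sup_{0\le y\le n}|W_x(a+y)-W_x(a)|>n$ in one of its columns. Then $\PP(E_n)\le C\tau^2e^{-n/2}$.

Let $n\ge n_0$ and suppose that no $E_{n'}$ with $n'>n$ occurs. Then $|W_x(a+y)-W_x(a)|\le n+1+y$ for all $y\ge0$, and all $U_{x,t}\le1-e^{-n-1}$. By (\ref{single}), one step raises $y=\max h^a-a$ by at most $C_T\sqrt{n+y}$, and so raises $\sqrt{n+y}$ by at most $C_T$. Throughout the box, therefore,
\begin{equation}\label{crude}
\max h^a-a\le(\sqrt n+C_T\tau)^2\le3n .
\end{equation}

For $n=n_0$ we need a sharper event, which must still involve only a bounded range of heights. Put $\eta=e^{-n_0-1}$. When all $U_{x,t}\le1-\eta$, define $\hat h$ like $h^a$, but with a ceiling at $a+4n_0$ and driven by $U_{x,t}/(1-\eta)$. Let $E_{n_0}$ be the event that $\hat h$ is defined and exceeds $a+2H$ somewhere in the box.

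If no $E_n$ with $n>n_0$ occurs, (\ref{single}) and (\ref{crude}) show that each update law of $h^a$ has mass at most $\eta$ above this ceiling. Its $U$-quantile is then at most the $U/(1-\eta)$-quantile of the law conditioned to lie below the ceiling. By induction and order, $h^a\le\hat h$.

Given that $\hat h$ is defined, it has the law of the confined dynamics. Compare it with the line $g$ of (\ref{stay}), centred at height $a+H$ on an interval containing the box. When $\hat h\le g$, an update of $\hat h$ is stochastically below the update of $g$ conditioned to be at least $a$. The two can thus be coupled so that $\hat h\le g$ as long as $g\ge a$. Hence $\PP(E_{n_0})\le\tau^{-16}$.

Call the box \emph{bad} at level $a$ if some $E_n$ with $n\ge n_0$ occurs, and then put $X_{ij}(a)=4n$ for the largest such $n$. Otherwise put $X_{ij}(a)=2H$. In all cases $h^a\le a+X_{ij}(a)$ in the box. The event $E_n$ depends only on the $U_{x,t}$ of the box and on the increments of $W$ in $[a,a+4n]$. Define
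\[
b_i(0)=0,\qquad b_i(j+1)=a+X_{ij}(a)\quad\text{with}\quad a=\max_{|i'-i|\le1}b_{i'}(j).
\]
By induction, $h_x(t)\le b_0(J)$ for $0\le x<\tau$ and $J=\lceil t/\tau\rceil$.

Tracing the maxima backwards writes $b_0(J)$ as a sum of $X$'s along a chain of $J$ boxes, whose successive indices $i$ differ by at most one. Thus $b_0(J)\le2HJ+\Sigma$, where $\Sigma$ is the contribution of the bad boxes. As for dilute lattice animals~\cite{martin}, we enumerate only these.

A list of the bad boxes and their values of $n$ determines all their levels. For a fixed list, the events $E_n$ involve disjoint time intervals and non-overlapping height intervals, so they are independent. Going backwards from $(0,J)$, a bad box that lies $d\ge1$ time intervals before the previous one has at most $2d+1$ positions, and the $d$'s add up to at most $J$. With $\theta=\tau^{-3}$, summing over lists gives
\[
\E e^{\theta(\Sigma-J)}\le\sum_{m\ge0}\Big[\sum_{d\ge1}(2d+1)e^{-\theta d}\sum_{n\ge n_0}e^{4\theta n}\PP(E_n)\Big]^m\le1+C\tau^{-10}.
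\]
By Jensen's inequality $\E\Sigma\le J+1$. Therefore
\[
A(t)\le(2\ell^{14}+2)(1+t/\tau).
\]
Since $p/(1024f)<\ell\le p/(512f)$, this is the upper bound in (\ref{area}). Theorem~\ref{main} is proved.

In summary, on lengths well below $1/f$ the substrate supplies enough gaps to hold the edge for a time $e^{c/Tf}$. On lengths well above $1/f$ no choice of traps can balance the force, and a time $e^{C/Tf}$ is enough for the edge to feel this imbalance.

\section{Discussion}
Within the line model, Theorem~\ref{main} establishes both proposals of~\cite{muller}. Restoring $\sigma$, the effective barrier $-T\ln v$ lies between $c\sigma^2/f$ and $C\sigma^2/f$. The line tension enters only the units and the range of validity. This is the form predicted by scaling~\cite{villain,ioffe}, with $\mu=1$.

By order, the velocity is positive for every $f>0$, so there is no dynamical transition at non-zero force. An observer nevertheless sees a threshold. Define it, for instance, as the infimum $f_{\rm obs}(t)$ of the positive forces for which $A(t)\ge\sqrt t$ in reduced units. The area increases with $f$. Inserting $f=c/(T\ln t)$ and $f=3C/(T\ln t)$ in (\ref{area}) gives, for large $t$ and in the original units,
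\begin{equation}\label{hyst}
\frac{c\,\sigma^2}{T\ln t}\le f_{\rm obs}(t)\le\frac{3C\sigma^2}{T\ln t}.
\end{equation}
By symmetry the same bounds hold for the drying threshold. The hysteresis loop thus closes, but only logarithmically in time.

The theorem also answers, for this model, the doubts recalled in the introduction. The ground state energy of a segment grows as $L\ln L$ because all scales contribute equally~\cite{otto}. Barriers escape this logarithm because short pieces can move one at a time, so that their costs form the geometric series in Lemma~\ref{relax}. A zero-velocity phase of the kind proposed in~\cite{monthus} does not occur. By Lemma~\ref{count}, an infinite line cannot sit in deep traps along its whole length. This argument says nothing about a line of fixed finite length at infinite time.

Several limits should be kept in mind. The constants $c$ and $C$ are far apart, and we have not shown that $\overline{h_x(t)}/t$ or $Tf\ln v$ converges. The proof uses harmonic elasticity, Brownian disorder and heat-bath updates, and does not give the random-bond exponent $1/4$. The model also omits the overhangs and dry holes seen in~\cite{muller}. In the full random-field Ising model, order is lost beyond a length whose logarithm scales as $\sigma^{-4/3}$~\cite{ding}. A line description can be expected to apply only well below that length, which requires weak disorder. Finally, measurements with hydrogen on rough cesium indicate that the finite width of the film edge can matter~\cite{rolley}. Whether a given substrate is described by (\ref{energy}) remains an experimental question.

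\section{Conclusion}
For an elastic film edge on a random-field substrate, the creep law with exponent $\mu=1$ follows from the microscopic dynamics at every positive temperature. Disorder does not stop the transition, but slows it down by a factor exponential in $\sigma^2/Tf$. The resulting hysteresis obeys (\ref{hyst}). The same conclusions hold for domain walls in two-dimensional random-field magnets, whenever they are described by the same line model.

\end{document}
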